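\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}
\title[Symmetry of minimizers]{SYMMETRY OF MINIMIZERS AND UMBILICITY OF SOBOLEV EXTREMALS IN THE HEISENBERG GROUP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq 9$ and $1<p\leq (n+5)/7$. We prove that every minimizer of $\int |\nabla_b u|^p+W(u)$ on the Heisenberg group $H_n$, with $\int F(u)$ prescribed, is rotationally symmetric about a vertical line. The functions $W$ and $F$ are monotone, and $W$ may be discontinuous. This covers the $L^p$ Sobolev, Gagliardo--Nirenberg and Faber--Krahn problems. In particular, the level sets of Sobolev extremals are umbilic, which answers a question of Cheng, Chiu, Hwang and Yang in this range. In every dimension we prove that the Sobolev extremal is symmetric and unique when $p$ is slightly less than $2$.
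\end{abstract}

\maketitle

\section{Introduction and statement of the results}

In Euclidean space the basic variational inequalities have radial extremals. The extremals of the Sobolev inequality are the functions of Aubin and Talenti (\cite{Au}, \cite{Ta}), and the ball has the least first Dirichlet eigenvalue among domains of given volume. In geometric terms, the level sets of the extremals are umbilic. The usual proofs go by symmetrization, or by reflection across hyperplanes (\cite{GNN}).

Neither tool is available in the Heisenberg group $H_n=\C^n\times\R$ (see Section 2 for the notation). Let $Q=2n+2$, $1\leq p<Q$ and $p^{\ast}=pQ/(Q-p)$. The sharp Sobolev inequality is
\begin{equation}
S_p\|u\|_{p^{\ast}}^p\leq\|\nabla_b u\|_p^p. \label{sob}
\end{equation}
For $p=2$ its extremals were found by Jerison and Lee (\cite{JL}; see also \cite{FL}). For $p=1$ it is Pansu's isoperimetric problem, a solution of which was recently given by Chen, Kao and Lien (\cite{CKL1}, \cite{CKL2}). All these proofs make use of an explicit candidate. For the other values of $p$, extremals exist (\cite{Va}) and their decay is known (\cite{Lo}), but there is no formula for them. As far as we know, there has been no symmetry result either. The moving plane method in $H_n$ (\cite{BP}) takes rotational symmetry as a hypothesis.

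Cheng, Chiu, Hwang and Yang (\cite{CCHY}) introduced umbilicity for hypersurfaces of $H_n$, $n\geq 2$, and used it to characterize Pansu spheres. They observed that the model solutions for $p=1$ and $p=2$ have umbilic level sets, and they asked whether the same holds for the Sobolev extremals for every $p$. In this paper we prove a symmetry principle which needs no candidate for the minimizer. It gives an affirmative answer when
\begin{equation}
n\geq 9\quad\text{and}\quad 1<p\leq\frac{n+5}{7}. \label{range}
\end{equation}

We call a function \textbf{rotationally symmetric} if, after a left translation, it agrees almost everywhere with a function of $|z|$ and $t$. Let $\mathcal{X}$ be the set of locally integrable $v\geq 0$ such that $\nabla_b v\in L^p(H_n)$ and $|\{v>s\}|<\infty$ for all $s>0$. Let $W,F:[0,\infty)\to[0,\infty)$ be nondecreasing, with $W(0)=F(0)=0$ and $F$ continuous. Put
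\begin{equation*}
E(v)=\int_{H_n}|\nabla_b v|^p+W(v).
\end{equation*}

\textbf{Definition 1.1.} A function $u\in\mathcal{X}$ is a \textbf{minimizer} if $E(u)<\infty$, $0<\int F(u)<\infty$, and $E(u)\leq E(v)$ for all $v\in\mathcal{X}$ with $\int F(v)=\int F(u)$.

\bigskip

\textbf{Theorem A.} \textit{Suppose (\ref{range}) holds. Then every minimizer is rotationally symmetric.}

\bigskip

\textbf{Corollary A$'$.} \textit{Suppose (\ref{range}) holds and $u$ is an extremal of (\ref{sob}). Then $u$ is rotationally symmetric. It is $C^1$ off its axis. Near each point off the axis where $\nabla_b u\neq 0$, the level set of $u$ is a smooth umbilic hypersurface.}

\bigskip

Thus, for each fixed $p>1$, the question of \cite{CCHY} is settled in all dimensions $n\geq\max\{9,7p-5\}$. Other choices of $W$ and $F$ give the following.

\bigskip

\textbf{Corollary 1.2.} \textit{Suppose (\ref{range}) holds.}

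(1) \textit{For $0<s<q<p^{\ast}$, every nonnegative extremal of the Gagliardo--Nirenberg inequality $\|u\|_q\leq C\|\nabla_b u\|_p^{\theta}\|u\|_s^{1-\theta}$ is rotationally symmetric.}

(2) \textit{If an open set $\Omega$ of finite volume minimizes the first Dirichlet eigenvalue of the $p$-sub-Laplacian among open sets of the same volume, then $1_{\Omega}$ is rotationally symmetric.}

\bigskip

For $p=2$ the method applies to solutions of either sign and to any smooth nonlinearity.

\bigskip

\textbf{Theorem 1.3.} \textit{Let $n\geq 9$ and $f\in C^{\infty}(\R)$. Suppose $u$ is a smooth solution of $-\Delta_b u=f(u)$ on $H_n$, with $\nabla_b u\in L^2$ and Morse index at most one. Then $u$ is rotationally symmetric.}

\bigskip

A separate, perturbative argument works in all dimensions and also gives uniqueness.

\bigskip

\textbf{Theorem 1.4.} \textit{For every $n\geq 1$ there is $p_n<2$ with the following property. For $p_n<p<2$ the extremal of (\ref{sob}) is unique up to left translations, dilations and constant multiples, and it is rotationally symmetric. For $n\geq 2$ all the conclusions of Corollary A$'$ hold.}

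\bigskip

These results leave the question of \cite{CCHY} open for the remaining pairs $(n,p)$, in particular for $p$ close to $Q$.

Theorems A and 1.3 come from one estimate. Let $0<\varepsilon\leq 1$. We put
\begin{equation*}
Du=(\nabla_b u,\varepsilon u_t),\qquad\Gamma=\varepsilon^2+|Du|^2,\qquad w=\Gamma^{(p-2)/2},\qquad\nu=\Gamma^{-1/2}Du.
\end{equation*}
When $p=2$ we also allow $\varepsilon=0$, with $w=1$ and $\nu=0$. Consider the equation
\begin{equation}
-\dv(wDu)=f(u)+\frac{g}{1+u^2}, \label{eq}
\end{equation}
where $f\in C^{\infty}(\R)$, and $g$ is a smooth function on $H_n$ which plays the role of an error. Its second variation is
\begin{equation*}
\cQ(\phi)=\int w\big(|D\phi|^2+(p-2)\langle\nu,D\phi\rangle^2\big)-V\phi^2,\qquad V=f'(u)-\frac{2ug}{(1+u^2)^2}.
\end{equation*}

\textbf{Definition 1.5.} A smooth solution of (\ref{eq}) in an open set is \textbf{weakly stable} if there is a locally integrable $\varphi\geq 0$ such that $\cQ(\phi)\geq 0$ for all compactly supported Lipschitz functions $\phi$ with $\int\varphi\phi=0$.

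\bigskip

Let $B_{\Lambda}=\{|z|<\Lambda,\ |t|<\Lambda^2\}$. For $a\in\C^n$, let $P_a$ be the orthogonal projection of $\C^n$ onto the orthogonal complement of the complex line $\C(z-a)$.

\bigskip

\textbf{Lemma B.} \textit{Suppose (\ref{range}) holds, $\Lambda\geq 1$, and $u$ is a weakly stable solution of (\ref{eq}) in a neighborhood of $\overline{B_{2\Lambda}}$. Then there is $a\in\C^n$ such that}
\begin{equation*}
\int_{B_{\Lambda}}w|P_a\nabla_b u|^2\leq C\int_{B_{2\Lambda}\setminus B_{\Lambda}}\Gamma^{p/2}+C_{\Lambda}\|g\|_{C^2(B_{2\Lambda})}.
\end{equation*}
\textit{Here $C$ depends only on $n$ and $p$, and $C_{\Lambda}$ depends only on $n$, $p$ and $\Lambda$.}

\bigskip

We prove Lemma B by testing $\cQ$ with a nonlinear expression in the derivatives of $u$ along rotations. Several ideas in the proof are borrowed. Summing a second variation over a family of test functions goes back to Lawson and Simons (\cite{LS}). Choosing a center so that the family becomes admissible is due to Hersch (\cite{He}), and was used on $H_n$ in \cite{FL}. The gain from taking the length of a vector of Jacobi fields is that of Sternberg and Zumbrun (\cite{SZ}). Our second identity in Proposition 4.2 is a weighted spherical analogue of the structure equation behind the formula for $e_n\alpha$ in \cite[Proposition 4.2]{CCHY}. Selecting a given minimizer by a penalized approximation follows \cite{CL} and \cite{CKL2}.

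In Section 2 we set up the calculus of rotation fields. In Section 3 we derive the corollaries from Theorem A. In Section 4 we estimate the second variation of the test function, using two divergence identities whose proof is postponed to Section 5. Section 6 contains the choice of the axis and the proofs of Lemma B and Theorem 1.3. In Section 7 we prove Theorem A and Theorem 1.4.

\section{Basic theory of rotation fields in $H_n$}

We regard vectors of $\C^n$ as columns and write $\langle v,v'\rangle=\operatorname{Re}v^{\ast}v'$. The group law is $(z,t)\circ(z',t')=(z+z',t+t'-\langle iz,z'\rangle)$. The left invariant horizontal frame is $\partial_{x_j}+y_j\partial_t$, $\partial_{y_j}-x_j\partial_t$. In this frame
\begin{equation*}
\nabla_b u=\nabla_z u-u_t\,iz\in\C^n.
\end{equation*}
Integrals are taken with respect to Lebesgue measure. Left translations and the rotations $(z,t)\mapsto(Uz,t)$, $U\in U(n)$, preserve this measure and $|Du|$.

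Let $u$ be a smooth solution of (\ref{eq}). For linear maps $A,A'$ from $\C^n\times\R$ to a Euclidean space we put
\begin{equation*}
(A,A')_{\nu}=\sum_j\langle A(v_j),A'(v_j)\rangle+(p-2)\langle A(\nu),A'(\nu)\rangle,
\end{equation*}
where $\{v_j\}$ is an orthonormal basis. Since $|\nu|\leq 1$, this is an inner product, and
\begin{equation}
\|A\|_{\nu}^2\leq\bar p\,|A|^2,\qquad\bar p=\max\{1,p-1\}. \label{pbar}
\end{equation}
We write $m=2n-4$. Condition (\ref{range}) says exactly that $p>1$ and $m\geq 14\bar p$.

Off the $t$-axis write $z=r\omega$ with $|\omega|=1$. Let $\tau=i\omega$, and let $\cH=(\C\omega)^{\perp}\subset\C^n$. For a scalar or vector valued function $\phi$, let $\delta\phi$ be the linear map $v\mapsto r\langle D\phi,v\rangle$, taken componentwise. If $v\in\cH$, then $\delta\phi(v)$ is the derivative along $v$ of the function $\phi(r\,\cdot\,,t)$ on the unit sphere $S^{2n-1}$.

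We use $\nabla$ and $\dv_S$ for the Levi-Civita connection and the divergence on the unit sphere, with $r$ and $t$ fixed. Let $S=\nabla^2u$ be the Hessian of $u(r\,\cdot\,,t)$. Let $J$ be multiplication by $i$ on $\cH$, extended by $J\tau=0$. Then
\begin{equation}
\nabla_v\tau=Jv,\qquad(\nabla_vJ)v'=\langle v',\tau\rangle v-\langle v,v'\rangle\tau. \label{sas}
\end{equation}
Define
\begin{equation*}
\mu=\langle\nabla u,\tau\rangle,\qquad\eta=-J\nabla u=-irP_0\nabla_b u,\qquad\rho=|\eta|.
\end{equation*}
From (\ref{sas}) we get
\begin{equation}
\nabla_v\eta=-JSv-\mu v+\langle v,\nabla u\rangle\tau,\qquad\dv_S\eta=-(m+2)\mu. \label{deta}
\end{equation}

For a Hermitian matrix $A$, let $R_A=\langle iAz,\nabla_z\rangle$ be the corresponding rotation field. Then $R_Au=\langle A\omega,\eta+\mu\omega\rangle=\tr(AK)$, where
\begin{equation*}
K=\mu\,\omega\omega^{\ast}+\tfrac12(\eta\omega^{\ast}+\omega\eta^{\ast}).
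\end{equation*}
So $K$ is a smooth Hermitian matrix with $\tr K=\mu$ and $|K|^2=\mu^2+\rho^2/2$.

Our test function is the $\C^n$-valued function
\begin{equation}
\psi=\eta+\rho\,\omega,\qquad|\psi|^2=2\rho^2=4|K|^2-4\mu^2. \label{psi}
\end{equation}
It is locally Lipschitz, also across the axis. Near the axis, $\rho$, $\mu$, $S$, $\delta\psi$ and $\delta K$ are $O(r)$. We extend $\cQ$ to vector valued functions by summing over the real components.

\bigskip

\textbf{Proposition 2.1.} \textit{Let $\cD=\|\delta\psi\|_{\nu}^2-4\|\delta K\|_{\nu}^2+4\|\delta\mu\|_{\nu}^2$. For every smooth compactly supported $\zeta$,}
\begin{equation}
\cQ(\zeta\psi)=\int\frac{w\zeta^2}{r^2}\cD+2\int w\rho^2\|D\zeta\|_{\nu}^2+\mathcal{E}. \label{Qpsi}
\end{equation}
\textit{Here $\mathcal{E}$ is a fixed finite linear combination of integrals $\int(\arctan u)\,R_A(\zeta^2R_Ag)$.}

\begin{proof}
Differentiating (\ref{eq}) along the rotations generated by $R_A$ gives
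\begin{equation*}
\int w(DR_Au,D\phi)_{\nu}-V(R_Au)\phi=\int\frac{R_Ag}{1+u^2}\,\phi.
\end{equation*}
Take $\phi=4\zeta^2R_Au$ and sum over an orthonormal basis of Hermitian matrices. Then subtract the same identity for $A=I$. By (\ref{psi}) the result is
\begin{equation*}
\int w\zeta^2\big(4\|DK\|_{\nu}^2-4\|D\mu\|_{\nu}^2\big)+\tfrac12w(D\zeta^2,D|\psi|^2)_{\nu}-V\zeta^2|\psi|^2=\mathcal{E}.
\end{equation*}
Here $\mathcal{E}$ is a combination of integrals $\int\zeta^2R_A(\arctan u)R_Ag$. These take the stated form after an integration by parts, since $R_A$ is divergence free. Finally,
\begin{equation*}
\|D(\zeta\psi)\|_{\nu}^2=\zeta^2\|D\psi\|_{\nu}^2+\tfrac12(D\zeta^2,D|\psi|^2)_{\nu}+|\psi|^2\|D\zeta\|_{\nu}^2,
\end{equation*}
and (\ref{Qpsi}) follows.
\end{proof}

The derivative of a Lipschitz function vanishes almost everywhere on its zero set. So almost everywhere on $\{\rho=0\}$ we have $\delta\eta=0$ and $\delta\psi=0$. By (\ref{deta}) we then have $\mu=0$, hence $K=0$, and hence $\delta K=0$ and $\delta\mu=0$. Thus $\cD=0$ almost everywhere on $\{\rho=0\}$.

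For the rest of this section we work at a point where $r>0$ and $\rho>0$. Put
\begin{equation*}
e=\eta/\rho,\qquad\bar e=ie,\qquad\cW=(\C\omega+\C e)^{\perp}\subset\C^n.
\end{equation*}
The real dimension of $\cW$ is $m$, and $\nabla u=\rho\bar e+\mu\tau$. Let $\Pi$ be the orthogonal projection onto $\cW$. Let $\theta_0,\theta_1,\theta_2$ be the linear forms dual to $\tau,e,\bar e$. The projection onto $\cH$ is $\omega'=(\theta_1+i\theta_2)e+\Pi$, and $\delta\omega=i\theta_0\omega+\omega'$. Since the $\cH$-component of $\nabla_b u$ is $r^{-1}\rho\bar e$,
\begin{equation}
\theta_1(\nu)=0,\qquad\Pi\nu=0,\qquad(p-2)\theta_2(\nu)=(p-2)\frac{\rho}{r\sqrt{\Gamma}}. \label{nu}
\end{equation}

Differentiating $\omega^{\ast}\eta=0$ determines the $\C\omega$-component of $\delta\eta$. We can therefore define an $\cH$-valued linear map $O$ by
\begin{equation}
\delta\eta=-\rho(\theta_1-i\theta_2)\omega+i\theta_0\eta-2\mu\omega'+O. \label{defO}
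\end{equation}
We decompose it as
\begin{equation*}
O=(\delta\rho+2\mu\theta_1)e+X\bar e+Z,
\end{equation*}
where $X$ is real valued and $Z$ is $\cW$-valued. We also name some blocks of the Hessian:
\begin{equation*}
\ell=\langle Se,e\rangle,\quad b=\langle Se,\bar e\rangle,\quad Y=\Pi Se,\quad Y'=\Pi S\bar e,\quad h=\Pi S|_{\cW}.
\end{equation*}
Write $h=h^++h^-$, where $h^+$ commutes with $J$ and $h^-$ anticommutes with $J$.

\bigskip

\textbf{Proposition 2.2.} \textit{We have}
\begin{equation}
\delta K=(\delta\mu-\rho\theta_1)\omega\omega^{\ast}+\tfrac12(O\omega^{\ast}+\omega O^{\ast})+\tfrac12(\eta\omega'^{\ast}+\omega'\eta^{\ast}). \label{dK}
\end{equation}
\textit{For $v\in\cW$,}
\begin{equation}
\begin{aligned}
X(e)&=-\ell, & X(\bar e)&=\mu-b=-\delta\rho(e), & X(v)&=-\langle Y,v\rangle,\\
Z(e)&=-JY, & Z(\bar e)&=-JY', & Z(v)&=\mu v-Jhv.
\end{aligned} \label{XZ}
\end{equation}
\textit{For $v\in\cH$,}
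\begin{equation}
\rho\,\delta(\log w)(v)=(p-2)\,\theta_2(\nu)\,\langle iO(\nu),v\rangle. \label{dw}
\end{equation}

\begin{proof}
Formula (\ref{dK}) follows from the definition of $K$ and (\ref{defO}). For $v\in\cH$, comparison of (\ref{deta}) with (\ref{defO}) gives $O(v)=\mu v-JSv$. Its components are listed in (\ref{XZ}).

For (\ref{dw}) we may assume $p\neq 2$. Take the constant Hermitian matrix $A=i(\omega v^{\ast}-v\omega^{\ast})$, with $\omega$ frozen at the given point. There $iA\omega=v$, so $R_A\Gamma=\delta\Gamma(v)$. Since rotations preserve $|D\cdot|$,
\begin{equation*}
R_A\Gamma=2\langle Du,DR_Au\rangle=\frac{2\sqrt{\Gamma}}{r}\tr\big(A\,\delta K(\nu)\big)=\frac{2\sqrt{\Gamma}}{r}\langle iO(\nu),v\rangle.
\end{equation*}
Now use $\log w=\frac{p-2}{2}\log\Gamma$ and (\ref{nu}).
\end{proof}

\section{Symmetry and umbilicity}

Let $\xi$ be the contact structure of $H_n$. At a point of a hypersurface $\Sigma$ where $T\Sigma\neq\xi$, let $\xi'$ be the largest complex subspace of $\xi\cap T\Sigma$. The point is called \textbf{umbilic} in \cite{CCHY} if the symmetric horizontal shape operator $\mathfrak{S}$ of $\xi\cap T\Sigma$ restricts to a multiple of the identity on $\xi'$.

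A $U(n)$-invariant hypersurface is umbilic at every such point off the axis (\cite[Proposition 3.1]{CCHY}). Indeed, $\xi'=\cH$ there, and $\mathfrak{S}$ commutes with the stabilizer $U(n-1)$ of the point. This group contains $-1$ on $\cH$, so $\mathfrak{S}$ preserves $\cH$. It is transitive on the unit sphere of $\cH$, so $\mathfrak{S}$ has only one eigenvalue there.

\begin{proof}[Proof of Corollary A$'$]
Apply (\ref{sob}) to $u_+$ and $u_-$. Since $p<p^{\ast}$, one of them must vanish. So we may assume $u\geq 0$. Then $u$ is a minimizer for $W=0$ and $F(s)=s^{p^{\ast}}$. By Theorem A, after a translation $u=v(t,y)$ with $y=|z|^2/2$.

We have $|\nabla_b u|^2=2y(v_t^2+v_y^2)$. Hence $v$ is a weak solution, in the half plane $y>0$, of
\begin{equation*}
-\dv\big(y^{n-1+p/2}|\nabla v|^{p-2}\nabla v\big)=\sigma y^{n-1}v^{p^{\ast}-1}
\end{equation*}
for a constant $\sigma>0$. In this equation the derivatives are Euclidean. The exponent $p^{\ast}$ is subcritical in the plane. So $v$ is locally bounded, positive, and of class $C^{1,\alpha}$ (\cite{To}). By Schauder theory it is smooth where $\nabla v\neq 0$. The level sets of $u$ are therefore smooth and $U(n)$-invariant at the points in question, hence umbilic.
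\end{proof}

\begin{proof}[Proof of Corollary 1.2]
In both cases we shall have a function $u$ which gives equality in an inequality
\begin{equation}
\Big(\int|\nabla_b v|^p\Big)^{\alpha}\Big(\int W_0(v)\Big)^{\beta}\geq c\int v^q\qquad(v\in\mathcal{X}) \label{mult}
\end{equation}
with $\alpha,\beta,c>0$. Choose $\kappa>0$ so that $\beta\int|\nabla_b u|^p=\alpha\kappa\int W_0(u)$. By the weighted inequality between arithmetic and geometric means, $u$ is a minimizer for $W=\kappa W_0$ and $F(v)=v^q$. So Theorem A applies to $u$.

For (1), take $W_0(v)=v^s$. For (2), take $W_0=1_{(0,\infty)}$, $q=p$, $\alpha=1$, $\beta=p/Q$ and $c=\lambda_1(\Omega)|\Omega|^{p/Q}$. By the minimality of $\Omega$ and scaling, (\ref{mult}) holds for compactly supported Lipschitz functions. By Lemma 7.1 below it holds on $\mathcal{X}$. Since $|\Omega|<\infty$, there is a first eigenfunction $u\geq 0$ of $\Omega$. Inserting it in (\ref{mult}) gives $|\{u>0\}|\geq|\Omega|$. So $\{u>0\}=\Omega$ up to a null set, and $u$ gives equality.
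\end{proof}

\section{Properties of the test function}

Let $\mathcal{N}$ be the orthogonal complement of $\R e\oplus\cW$ in $\C^n\times\R$. By (\ref{nu}) it contains $\nu$. Let $X_0$ and $Z_0$ be the restrictions of $X$ and $Z$ to $\mathcal{N}$, extended by zero on $\R e\oplus\cW$. Put
\begin{equation*}
\mathcal{R}=\rho\,\delta\mu(e)-\mu\,\delta\rho(e),\qquad\gamma=\rho\theta_0+(\rho-2\mu)\theta_2.
\end{equation*}

\textbf{Proposition 4.1.} \textit{Where $\rho>0$,}
\begin{align*}
\cD={}&8\mathcal{R}-6\rho^2-8\mu^2-m(\rho+\mu)^2-\ell^2-2|Y|^2-|h|^2-\|Z_0\|_{\nu}^2\\
&+\rho^2\|\theta_0+\theta_2\|_{\nu}^2+\|\gamma\|_{\nu}^2+2(X_0,\gamma)_{\nu}-\|X_0\|_{\nu}^2.
\end{align*}

\begin{proof}
By (\ref{defO}) and (\ref{dK}), in each direction $v$ we have
\begin{align*}
\delta\psi&=\big(\delta\rho-\rho\theta_1+i\rho(\theta_0+\theta_2)\big)\omega+\big(\delta\rho+\rho\theta_1+i(X+\gamma)\big)e+Z+(\rho-2\mu)\Pi,\\
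|\delta K|^2&=(\delta\mu-\rho\theta_1)^2+\tfrac12|O|^2+\rho^2\theta_1^2+\tfrac12\rho^2|\Pi|^2.
\end{align*}
Hence $|\delta\psi|^2-4|\delta K|^2+4(\delta\mu)^2$ is the following quadratic form in $v$:
\begin{multline*}
8\theta_1(\rho\,\delta\mu-\mu\,\delta\rho)-(6\rho^2+8\mu^2)\theta_1^2+\rho^2(\theta_0+\theta_2)^2+(X+\gamma)^2-2X^2\\
+|Z+(\rho-2\mu)\Pi|^2-2|Z|^2-2\rho^2|\Pi|^2.
\end{multline*}
The function $\cD$ is its trace plus $p-2$ times its value at $\nu$. We evaluate it with (\ref{XZ}).

The value at $e$ is $8\mathcal{R}-6\rho^2-8\mu^2-\ell^2-|Y|^2$. Since $\tr(Jh)=0$, the trace over $\cW$ is
\begin{equation*}
-|Y|^2+m\big((\rho-\mu)^2-2\mu^2-2\rho^2\big)-|h|^2=-|Y|^2-m(\rho+\mu)^2-|h|^2.
\end{equation*}
On $\mathcal{N}$ we have $\theta_1=0$ and $\Pi=0$. The trace over $\mathcal{N}$ and the value at $\nu$ give the remaining terms.
\end{proof}

The main negative term is $-m(\rho+\mu)^2$. It degenerates when $\mu=-\rho$, and nothing in $\cD$ controls $\mathcal{R}$. Both defects can be removed by subtracting divergences.

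The vector fields $\rho\eta$ and $\rho JY=J\Pi S\eta$ are tangent to the spheres. Extend them by zero on $\{\rho=0\}$. They are locally Lipschitz off the axis, because $\Pi$ is a smooth function of $(\omega,\eta)$ for $\eta\neq 0$ and is homogeneous of degree zero in $\eta$. Put
\begin{equation*}
I_1=w^{-1}\dv_S(w\rho\eta),\qquad I_2=w^{-1}\dv_S(w\rho JY).
\end{equation*}
Both vanish almost everywhere on $\{\rho=0\}$.

\bigskip

\textbf{Proposition 4.2.} \textit{Where $\rho>0$,}
\begin{align*}
I_1&=-(m+2)\rho\mu-\rho(X_0,\theta_2)_{\nu},\\
I_2&=m(\mathcal{R}-\rho^2-\mu^2)-\ell\tr h+|h^+|^2-|h^-|^2+|Y|^2+(\langle Y,Z_0\rangle,\theta_2)_{\nu}.
\end{align*}

The proof is given in Section 5.

\bigskip

\textbf{Proposition 4.3.} \textit{Suppose $m\geq 14\bar p$. Then, where $\rho>0$,}
\begin{equation*}
\cD-\frac83I_1-\frac8mI_2\leq-\rho^2-2|Y|^2.
\end{equation*}

\begin{proof}
By Propositions 4.1 and 4.2, the left side equals $T_1+T_2+T_3+T_4$, where
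\begin{align*}
T_1&=-\ell^2+\tfrac8m\ell\tr h-\big(1+\tfrac8m\big)|h^+|^2-\big(1-\tfrac8m\big)|h^-|^2,\\
T_2&=-\big(2+\tfrac8m\big)|Y|^2-\tfrac8m(\langle Y,Z_0\rangle,\theta_2)_{\nu}-\|Z_0\|_{\nu}^2,\\
T_3&=\rho^2\|\theta_0+\theta_2\|_{\nu}^2+\|\gamma\|_{\nu}^2+2\big(X_0,\gamma+\tfrac43\rho\theta_2\big)_{\nu}-\|X_0\|_{\nu}^2,\\
T_4&=2\rho^2+\tfrac{16}3\rho\mu-m\big(\rho^2-\tfrac23\rho\mu+\mu^2\big).
\end{align*}
Since $(\tr h)^2\leq m|h^+|^2$, completing the square in $\ell$ gives $T_1\leq(\frac8m-1)|h|^2\leq 0$. Completing the square in $Z_0$ and using (\ref{pbar}), we get
\begin{equation*}
T_2\leq-\Big(2+\frac8m-\frac{16\bar p}{m^2}\Big)|Y|^2\leq-2|Y|^2.
\end{equation*}
The forms $\theta_0$ and $\theta_2$ are orthonormal. Completing the square in $X_0$ therefore gives
\begin{equation*}
T_3\leq\bar p\Big(4\rho^2+(\rho-2\mu)^2+\big(\tfrac73\rho-2\mu\big)^2\Big)=\bar p\Big(\tfrac{94}9\rho^2-\tfrac{40}3\rho\mu+8\mu^2\Big).
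\end{equation*}
The form multiplied by $m$ in $T_4$ is positive definite, so we may replace $m$ by $14\bar p$ there. We obtain
\begin{equation*}
T_3+T_4\leq 2\rho^2+\tfrac{16}3\rho\mu-\bar p\Big(\tfrac{32}9\rho^2+4\rho\mu+6\mu^2\Big).
\end{equation*}
The last form is also positive definite, and $\bar p\geq 1$. Hence
\begin{equation*}
T_3+T_4\leq-\tfrac{14}9\rho^2+\tfrac43\rho\mu-6\mu^2\leq-\rho^2.\qedhere
\end{equation*}
\end{proof}

\section{Proof of Proposition 4.2}

We compute on the unit sphere, with $r$ and $t$ fixed. By (\ref{deta}), (\ref{XZ}) and (\ref{dw}),
\begin{align*}
I_1&=\rho\dv_S\eta+\rho\,e(\rho)+\rho^2e(\log w)\\
&=-(m+2)\rho\mu-\rho X(\bar e)-(p-2)\rho\,\theta_2(\nu)X(\nu).
\end{align*}
This is the first formula.

For the second, let $\mathcal{J}=J\Pi$. It is the skew endomorphism
\begin{equation*}
\mathcal{J}v=Jv-\langle v,e\rangle\bar e+\langle v,\bar e\rangle e,
\end{equation*}
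and $\rho JY=\mathcal{J}S\eta$. Let $\{v_j\}$ be an orthonormal frame of the sphere, and write $\dv_S\mathcal{J}=\sum_j(\nabla_{v_j}\mathcal{J})v_j$. Then
\begin{equation}
\dv_S(\rho JY)=-\langle S\eta,\dv_S\mathcal{J}\rangle-\sum_j\langle(\nabla_{v_j}S)\mathcal{J}v_j,\eta\rangle-\sum_j\langle\nabla_{v_j}\eta,S\mathcal{J}v_j\rangle. \label{three}
\end{equation}
We treat the three terms in turn.

\textit{The first term.} For $v\in\cH$, (\ref{sas}) gives
\begin{equation*}
\nabla_v(\rho\bar e)=Sv-\mu Jv-v(\mu)\tau,\qquad v(\mu)=\langle Sv,\tau\rangle+\rho\langle\bar e,Jv\rangle.
\end{equation*}
From this, (\ref{deta}), and $e(\rho)=b-\mu$, we read off
\begin{align*}
\rho\nabla_e\bar e&=\ell e+Y-\rho\tau, & \rho\dv_S\bar e&=\ell+\tr h,\\
\rho\nabla_{\bar e}e&=-(b+\mu)\bar e-JY'+\rho\tau, & \rho\dv_Se&=-b-(m+1)\mu,
\end{align*}
and $\langle Se,\tau\rangle=e(\mu)-\rho$. By (\ref{sas}) we have $\dv_SJ=-(m+2)\tau$. Hence
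\begin{align*}
\rho\dv_S\mathcal{J}&=\rho\big(-(m+2)\tau-\nabla_e\bar e-(\dv_Se)\bar e+\nabla_{\bar e}e+(\dv_S\bar e)e\big)\\
&=-m\rho\tau+m\mu\bar e+(\tr h)e-Y-JY'.
\end{align*}
Since $\mathcal{R}=\rho\,e(\mu)-\mu b+\mu^2$, the first term of (\ref{three}) equals
\begin{equation*}
m(\mathcal{R}-\rho^2-\mu^2)-\ell\tr h+|Y|^2+\langle Y,JY'\rangle.
\end{equation*}

\textit{The second term.} Since $\mathcal{J}$ is skew, the sum is a combination of expressions $(\nabla_vS)v'-(\nabla_{v'}S)v$ with $v,v'\in\cW$. On the unit sphere such an expression equals $\langle v',\nabla u\rangle v-\langle v,\nabla u\rangle v'$. It vanishes because $\nabla u\perp\cW$. So the second term is zero.

\textit{The third term.} Choose the frame so that $v_1,\dots,v_m$ span $\cW$. Only these vectors contribute. For them $\nabla_{v_j}\eta=-JSv_j-\mu v_j$, and the $\cH$-component of $Sv_j$ is $hv_j+\langle Y,v_j\rangle e+\langle Y',v_j\rangle\bar e$. Using $\tr(hJ)=0$, we find that the third term equals
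\begin{equation*}
\sum_{j=1}^m\langle JSv_j,SJv_j\rangle=|h^+|^2-|h^-|^2-2\langle Y,JY'\rangle.
\end{equation*}

Adding the three terms and using $Z(\bar e)=-JY'$, we get
\begin{equation*}
\dv_S(\rho JY)=m(\mathcal{R}-\rho^2-\mu^2)-\ell\tr h+|h^+|^2-|h^-|^2+|Y|^2+\langle Y,Z(\bar e)\rangle.
\end{equation*}
By (\ref{dw}), the derivative of $\log w$ along $\rho JY$ is $(p-2)\theta_2(\nu)\langle Y,Z(\nu)\rangle$. Together with $\langle Y,Z(\bar e)\rangle$ it makes up $(\langle Y,Z_0\rangle,\theta_2)_{\nu}$. This proves Proposition 4.2. \qed

\section{The choice of the axis and proof of Lemma B}

\begin{proof}[Proof of Lemma B]
Choose $\zeta\in C_c^{\infty}(B_{2\Lambda})$ with $0\leq\zeta\leq 1$, $\zeta=1$ on $B_{\Lambda}$, and $|D\zeta|\leq C/\Lambda$. For $a\in\C^n$, the test function (\ref{psi}) relative to the axis $\{z=a\}$ is
\begin{equation*}
\psi_a=-i|z-a|P_a\nabla_b u+|P_a\nabla_b u|(z-a).
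\end{equation*}
Let $\varphi$ be as in Definition 1.5, and put
\begin{equation*}
M(a)=\int\varphi\,\zeta\psi_a\in\C^n.
\end{equation*}
The map $M$ is continuous. Let $\rho_a=|z-a||P_a\nabla_b u|$. If $|a|=6\Lambda$ and $|z|\leq 2\Lambda$, then
\begin{equation*}
\langle\psi_a,-a\rangle=\langle\psi_a,z-a\rangle-\langle\psi_a,z\rangle\geq\rho_a\big(|z-a|-\sqrt2\,|z|\big)\geq 0.
\end{equation*}
So $\langle M(a),a\rangle\leq 0$ on the sphere $|a|=6\Lambda$. By Brouwer's theorem there is $a$ with $|a|\leq 6\Lambda$ and $M(a)=0$. For this $a$, every component of $\zeta\psi_a$ is admissible, and so $\cQ(\zeta\psi_a)\geq 0$.

Apply a left translation which takes $\{z=a\}$ to the $t$-axis, and carry $u$, $g$ and $\zeta$ along. On the support of $\zeta$ we then have $r\leq 8\Lambda$. Since $|a|\leq 6\Lambda$ and $\arctan u$ is bounded, the error in Proposition 2.1 satisfies $|\mathcal{E}|\leq C_{\Lambda}\|g\|_{C^2(B_{2\Lambda})}$.

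Set $Y=0$ where $\rho=0$. The divergence theorem on each sphere $\{r,t\text{ constant}\}$ gives
\begin{equation*}
\Big|\int\frac{w\zeta^2}{r^2}I_1\Big|\leq 2\int\frac{w\zeta}{r}|D\zeta|\rho^2,\qquad\Big|\int\frac{w\zeta^2}{r^2}I_2\Big|\leq 2\int\frac{w\zeta}{r}|D\zeta|\rho|Y|.
\end{equation*}
All the integrands are bounded near the axis. Combining these estimates with Propositions 2.1 and 4.3, we obtain
\begin{equation*}
\int\frac{w\zeta^2}{r^2}(\rho^2+2|Y|^2)\leq C\int\frac{w\zeta}{r}|D\zeta|\rho(\rho+|Y|)+C\int w\rho^2|D\zeta|^2+|\mathcal{E}|.
\end{equation*}
By Young's inequality,
\begin{equation*}
\int\frac{w\zeta^2\rho^2}{r^2}\leq C\int w\rho^2|D\zeta|^2+2|\mathcal{E}|.
\end{equation*}
Now $w\rho^2\leq r^2\Gamma^{p/2}\leq 64\Lambda^2\Gamma^{p/2}$. In the original coordinates, $\rho/r=|P_a\nabla_b u|$ and $D\zeta$ is supported in $B_{2\Lambda}\setminus B_{\Lambda}$. The lemma follows.
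\end{proof}

\textbf{Lemma 6.1.} \textit{Let $n\geq 2$ and $p>1$. Suppose $v_j\to v$ in $L^1_{loc}$, the gradients $\nabla_b v_j$ are bounded in $L^p_{loc}$, and $P_{a_j}\nabla_b v_j\to 0$ in $L^p_{loc}$ for some $a_j\in\C^n$. Then $v$ is rotationally symmetric or independent of $t$.}

\begin{proof}
We have $\nabla_b v_j\to\nabla_b v$ weakly in $L^p_{loc}$. Suppose first that a subsequence of $a_j$ converges to $a$. Then $P_{a_j}\to P_a$ boundedly almost everywhere, so $P_a\nabla_b v=0$. Translate so that $a=0$. Off the axis, the distribution $v$ is annihilated by all smooth sections of $\cH$, hence also by their brackets. These span the tangent spaces of the spheres $\{r,t\text{ constant}\}$. So $v$ depends only on $r$ and $t$.

Otherwise, along a subsequence, $P_{a_j}$ converges locally uniformly to the projection onto a fixed complex hyperplane. Then $v$ is annihilated by the left invariant fields in the directions $e$ and $ie$, for a unit vector $e$ in that hyperplane. Their bracket is $-2\partial_t$.
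\end{proof}

\begin{proof}[Proof of Theorem 1.3]
Take $p=2$, $\varepsilon=0$ and $g=0$. On $B_{3\Lambda}$ the second Dirichlet eigenvalue of $-\Delta_b-f'(u)$ is nonnegative, and a first eigenfunction $\varphi$ can be chosen nonnegative. So $u$ is weakly stable there. Let $\Lambda\to\infty$ in Lemma B and apply Lemma 6.1. If $u$ is independent of $t$, then it is constant, because $\nabla_b u\in L^2$.
\end{proof}

\section{Proof of Theorem A and beyond}

A minimizer need not be smooth, and it need not satisfy an equation. We therefore approximate it by solutions of (\ref{eq}).

\bigskip

\textbf{Lemma 7.1.} \textit{For $v\in\mathcal{X}$ there are compactly supported Lipschitz functions $v_j\geq 0$ such that $v_j\to v$ almost everywhere and}
\begin{equation*}
\limsup\int|\nabla_b v_j|^p\leq\int|\nabla_b v|^p,\qquad\limsup\int W(v_j)\leq\int W(v).
\end{equation*}

\begin{proof}
The function $\min\{(v-s)_+,M\}$ is bounded and vanishes outside a set of finite measure. Multiply it by a cutoff of large radius. This gives a compactly supported $v'\leq v$, and it changes the gradient by an arbitrarily small amount in $L^p$.

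Let $v''$ be a left convolution of $v'$ with a mollifier. This does not increase the $L^p$ norm of $\nabla_b$. As the mollifier shrinks, the measure of the set $\{(v''-s)_+>v'\}$ tends to zero. Hence
\begin{equation*}
\int W((v''-s)_+)\leq\int W(v)+W(M)\cdot o(1).
\end{equation*}
Let $s\to 0$ and $M\to\infty$, and take a diagonal sequence of the functions $(v''-s)_+$.
\end{proof}

\textbf{Proposition 7.2.} \textit{Let $1<p<Q$ and let $u$ be a minimizer. Let $B=B_L$ for some $L>0$, and let $0<\kappa<1/3$. Then there is a weakly stable solution $\tilde u$ in $B$ of an equation (\ref{eq}), with $\varepsilon>0$, such that}
\begin{equation*}
\|g\|_{C^2(B)}\leq\kappa,\qquad\int_B\Gamma^{p/2}\leq E(u)+1,\qquad\|\arctan\tilde u-\arctan u\|_{L^2(B)}\leq 4\kappa.
\end{equation*}

\begin{proof}
Let $c=\int F(u)$, and put $\Phi(x)=E(u)\min\{1,x/c\}$ for $x\in\R$. A dilation by the factor $\lambda$ multiplies $\int F(v)$ by $\lambda^Q$, and it multiplies $E(v)$ by at most $\max\{1,\lambda^Q\}$. So the minimality of $u$ gives
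\begin{equation}
E(v)\geq\Phi\Big(\int F(v)\Big)\qquad\text{for all }v\in\mathcal{X}\text{ with }\int F(v)<\infty. \label{Phi}
\end{equation}

Choose $\chi\in C_c^{\infty}(H_n)$ with $\|\chi-\arctan u\|_{L^2(B)}\leq\kappa$. Then choose $0<\lambda<1$ with $2\lambda\|\chi\|_{C^2}\leq\kappa$. By Lemma 7.1 and Fatou's lemma, there is a compactly supported Lipschitz function $v\geq 0$ with
\begin{equation*}
E(v)-\Phi\Big(\int F(v)\Big)\leq\lambda\kappa^2,\qquad\|\arctan v-\arctan u\|_{L^2(B)}\leq\kappa.
\end{equation*}
Let $\Omega$ be a Euclidean ball containing $\overline B$ and the support of $v$.

For small $s>0$ put $k(x)=\min\{(x-s)_+,\max v\}$. Let $\beta\geq 0$ be a smooth function of integral one supported in $(0,1)$. Define
\begin{gather*}
\tilde W(x)=\int W(k(x+sy))\beta(y)\,dy,\qquad\tilde F(x)=\int F(k(x-sy))\beta(y)\,dy,\\
\tilde\Phi(x)=\int\Phi(x-sy)\beta(y)\,dy.
\end{gather*}
These functions are smooth and nondecreasing, with bounded derivatives. They satisfy $\tilde W\geq W\circ k$, $\tilde F\leq F\circ k$ and $\tilde\Phi\leq\Phi$. Also $\tilde W\leq W$ on $[0,\infty)$.

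On the Euclidean Sobolev space $W_0^{1,p}(\Omega)$ consider
\begin{equation*}
\mathcal{F}(\phi)=\int_{\Omega}\Big((\varepsilon^2+|D\phi|^2)^{p/2}+\tilde W(\phi)\Big)-\tilde\Phi\Big(\int_{\Omega}\tilde F(\phi)\Big).
\end{equation*}
Applying (\ref{Phi}) to $k(\phi)$ shows that $\mathcal{F}\geq 0$. If $s$ and $\varepsilon$ are small enough, then $\mathcal{F}(v)\leq 2\lambda\kappa^2$.

Since $\varepsilon>0$ and $\tilde\Phi\leq E(u)$, the direct method gives a minimizer $\tilde u$ of
\begin{equation}
\mathcal{F}(\phi)+\lambda\int_B(\arctan\phi-\chi)^2. \label{pen}
\end{equation}
Comparison with $v$ shows that the minimum is at most $6\lambda\kappa^2$. This gives $\|\arctan\tilde u-\chi\|_{L^2(B)}\leq 3\kappa$ and $\int_{\Omega}\Gamma^{p/2}\leq E(u)+1$.

In $B$ the Euler--Lagrange equation has the form (\ref{eq}), with $g=2\lambda\chi/p$ and with $f$ smooth and bounded. It is a nondegenerate equation of $p$-Laplace type for a smooth Riemannian metric. So $\tilde u$ is $C^{1,\alpha}$ (\cite{To}), and hence smooth, in $B$.

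Finally, let $\phi$ be Lipschitz with compact support in $B$, and suppose $\int\tilde F'(\tilde u)\phi=0$. Then the term containing $\tilde\Phi''$ drops out of the second derivative of (\ref{pen}) in the direction $\phi$. This derivative therefore equals $p\,\cQ(\phi)$. So $\tilde u$ is weakly stable, with $\varphi=\tilde F'(\tilde u)\geq 0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $j\geq 4$. Apply Proposition 7.2 with $L=2^{2j+1}$. Take $\kappa\leq 1/j$ so small that $C_{\Lambda}\kappa\leq 1/j$ for $\Lambda=2^j,2^{j+1},\dots,2^{2j-1}$. Call the solution $u_j$.

The $j$ shells $B_{2\Lambda}\setminus B_{\Lambda}$ are disjoint. So on one of them the integral of $\Gamma^{p/2}$ is at most $(E(u)+1)/j$. By Lemma B there is $a_j\in\C^n$ with
\begin{equation*}
\int_{B_{2^j}}w\,|P_{a_j}\nabla_b u_j|^2\leq C/j.
\end{equation*}
If $p\geq 2$, the integrand is at least $|P_{a_j}\nabla_b u_j|^p$. If $p<2$, H\"older's inequality gives
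\begin{equation*}
\int_{B_{2^j}}|P_{a_j}\nabla_b u_j|^p\leq(C/j)^{p/2}(E(u)+1)^{1-p/2}.
\end{equation*}
In both cases Lemma 6.1 applies to $v_j=\arctan u_j$, which converges to $\arctan u$ in $L^2_{loc}$. The function $u$ is not independent of $t$, because some set $\{u>s\}$ has finite positive measure. Hence $u$ is rotationally symmetric.
\end{proof}

\begin{proof}[Proof of Theorem 1.4]
Write $q=p^{\ast}$ and $q_0=2+2/n$. As in Section 3, extremals do not change sign. We call a nonnegative extremal \textit{normalized} if $\int u^q=S_p^{Q/p}$. Then $\int|\nabla_b u|^p=\int u^q$ and $-\dv(|\nabla_b u|^{p-2}\nabla_b u)=u^{q-1}$. The group $G$ of left translations and dilations acts on normalized extremals, with the factor that preserves the $L^q$ norm.

We use two known facts about $p=2$.

(a) The normalized extremals form the $G$-orbit of a multiple $U$ of $((1+|z|^2)^2+4t^2)^{-n/2}$ (\cite{JL}).

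(b) Suppose $v\in L^{q_0}$, $\nabla_b v\in L^2$ and $\int U^{q_0-1}v=0$. Then
\begin{equation*}
\int|\nabla_b v|^2\geq(q_0-1)\int U^{q_0-2}v^2,
\end{equation*}
and equality holds only if $v$ lies in the tangent space $\mathcal{T}$ of the orbit at $U$ (\cite{MU}).

\textit{Step 1: compactness.} Let $p_j\uparrow 2$, and let $u_j$ be normalized extremals. Test functions show that $\limsup S_{p_j}\leq S_2$. Applying the case $p=1$ of (\ref{sob}) to powers shows that $\inf S_{p_j}>0$.

Fix a small $\kappa>0$. Acting by $G$, we may assume that the largest mass of $u_j^{q_j}$ on a unit Kor\'anyi ball equals $\kappa$, and that it is attained at the origin. Test the equation with $\zeta^{p_j}u_j\min\{u_j,M\}^{p_j/Q}$, where $\zeta$ is a cutoff in a unit ball. If $\kappa$ is small, the right side is absorbed by (\ref{sob}). Letting $M\to\infty$, we find that $u_j$ is bounded in $L^{(1+1/Q)q_j}_{loc}$.

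By Rellich's theorem, a subsequence converges almost everywhere and in $L^{q_0}_{loc}$ to some $u_{\infty}\neq 0$. Testing with $\zeta u_j$, where $\zeta$ is a cutoff for $B_L$ in $B_{2L}$, gives
\begin{equation*}
\int_{B_L}|\nabla_b u_j|^{p_j}\leq\int_{B_{2L}}u_j^{q_j}+C\|u_j\|_{L^{q_j}(B_{2L}\setminus B_L)}.
\end{equation*}
Let $j\to\infty$ and then $L\to\infty$. We obtain $\int|\nabla_b u_{\infty}|^2\leq\int u_{\infty}^{q_0}\leq S_2^{Q/2}$. By (\ref{sob}), both inequalities are equalities. So, by (a), we may assume that $u_{\infty}=U$ and that $u_j^{q_j}\to U^{q_0}$ in $L^1$.

Fix a nonzero $U(n)$-invariant function $\zeta_0\geq 0$ in $C_c^{\infty}(H_n)$. The elements of $\mathcal{T}$ are real analytic, so the form $\int\zeta_0vv'$ is positive definite on $\mathcal{T}$. By the inverse function theorem, we can act on $u_j$ by elements of $G$ tending to the identity so that
\begin{equation}
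\int\zeta_0(u_j-U)v=0\qquad\text{for all }v\in\mathcal{T}. \label{gauge}
\end{equation}

\textit{Step 2: two such sequences coincide for large $j$.} Suppose $u_j\neq\tilde u_j$ are two sequences as in Step 1, both satisfying (\ref{gauge}). Put $w_j=(|\nabla_b u_j|+|\nabla_b\tilde u_j|)^{p_j-2}$. Let $v_j$ be the positive multiple of $\tilde u_j-u_j$ with $\int w_j|\nabla_b v_j|^2=1$. The integrand is taken to be zero where both gradients vanish.

For $1<p\leq 2$ we have
\begin{equation*}
\langle|y|^{p-2}y-|x|^{p-2}x,\,y-x\rangle\geq(p-1)(|x|+|y|)^{p-2}|y-x|^2.
\end{equation*}
Subtracting the two equations and testing with $v_j$ therefore gives
\begin{equation}
p_j-1\leq\int\frac{\tilde u_j^{q_j-1}-u_j^{q_j-1}}{\tilde u_j-u_j}\,v_j^2. \label{lin}
\end{equation}
By H\"older's inequality, $\int|\nabla_b v_j|^{p_j}\leq C^{1-p_j/2}$, and the right side tends to $1$. So $\|v_j\|_{q_j}$ is bounded. A subsequence of $v_j$ converges almost everywhere to some $v\in L^{q_0}$ with $\int|\nabla_b v|^2\leq 1$.

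The functions $u_j^{q_j}$ and $\tilde u_j^{q_j}$ converge in $L^1$. So H\"older's inequality and Vitali's theorem allow us to pass to the limit in (\ref{lin}), and also in the identity $\int(\tilde u_j^{q_j}-u_j^{q_j})=0$ after dividing by the same factor as in $v_j$. We obtain
\begin{equation*}
(q_0-1)\int U^{q_0-2}v^2\geq 1,\qquad\int U^{q_0-1}v=0.
\end{equation*}
By (b), $v$ is a nonzero element of $\mathcal{T}$. But (\ref{gauge}) gives $\int\zeta_0v^2=0$, a contradiction.

Steps 1 and 2 prove uniqueness for $p$ close to $2$. The conditions in Step 1 and (\ref{gauge}) are invariant under $U(n)$. So Step 2 also applies to $\tilde u_j=u_j\circ R_j$, for any $R_j\in U(n)$. This proves rotational symmetry. The remaining assertions follow as in Section 3.
\end{proof}

In the proof of Theorem A, the restriction (\ref{range}) entered through Proposition 4.3, where the gain from the $2n-4$ directions of $\cW$ has to exceed a loss proportional to $\max\{1,p-1\}$. We do not know whether the restriction is needed.

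\bigskip

\textbf{Question.} \textit{Does Theorem A hold for all $n\geq 2$ and $1<p<Q$? Is the extremal of (\ref{sob}) unique up to symmetries throughout the range (\ref{range})?}

\begin{thebibliography}{99}

\bibitem{Au} Aubin, T., \textit{Probl\`emes isop\'erim\'etriques et espaces de Sobolev}, J. Diff. Geom., 11 (1976) 573--598.

\bibitem{BP} Birindelli, I. and Prajapat, J., \textit{Nonlinear Liouville theorems in the Heisenberg group via the moving plane method}, Comm. Partial Differential Equations, 24 (1999) 1875--1890.

\bibitem{CKL1} Chen, W.-C., Kao, W.-T., and Lien, C.-K., \textit{The sharp isoperimetric inequality in the first Heisenberg group}, arXiv:2610.07632.

\bibitem{CKL2} Chen, W.-C., Kao, W.-T., and Lien, C.-K., \textit{The isoperimetric inequality in higher-dimensional Heisenberg groups}, arXiv:2610.03905.

\bibitem{CCHY} Cheng, J.-H., Chiu, H.-L., Hwang, J.-F., and Yang, P., \textit{Umbilicity and characterization of Pansu spheres in the Heisenberg group}, J. Reine Angew. Math., 738 (2018) 203--235.

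\bibitem{CL} Cicalese, M. and Leonardi, G. P., \textit{A selection principle for the sharp quantitative isoperimetric inequality}, Arch. Ration. Mech. Anal., 206 (2012) 617--643.

\bibitem{FL} Frank, R. L. and Lieb, E. H., \textit{Sharp constants in several inequalities on the Heisenberg group}, Ann. of Math., 176 (2012) 349--381.

\bibitem{GNN} Gidas, B., Ni, W.-M., and Nirenberg, L., \textit{Symmetry and related properties via the maximum principle}, Comm. Math. Phys., 68 (1979) 209--243.

\bibitem{He} Hersch, J., \textit{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris, 270 (1970) 1645--1648.

\bibitem{JL} Jerison, D. and Lee, J. M., \textit{Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem}, J. Amer. Math. Soc., 1 (1988) 1--13.

\bibitem{LS} Lawson, H. B. and Simons, J., \textit{On stable currents and their application to global problems in real and complex geometry}, Ann. of Math., 98 (1973) 427--450.

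\bibitem{Lo} Loiudice, A., \textit{Optimal decay of $p$-Sobolev extremals on Carnot groups}, J. Math. Anal. Appl., 470 (2019) 619--631.

\bibitem{MU} Malchiodi, A. and Uguzzoni, F., \textit{A perturbation result for the Webster scalar curvature problem on the CR sphere}, J. Math. Pures Appl., 81 (2002) 983--997.

\bibitem{SZ} Sternberg, P. and Zumbrun, K., \textit{Connectivity of phase boundaries in strictly convex domains}, Arch. Ration. Mech. Anal., 141 (1998) 375--400.

\bibitem{Ta} Talenti, G., \textit{Best constant in Sobolev inequality}, Ann. Mat. Pura Appl., 110 (1976) 353--372.

\bibitem{To} Tolksdorf, P., \textit{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations, 51 (1984) 126--150.

\bibitem{Va} Vassilev, D., \textit{Existence of solutions and regularity near the characteristic boundary for sub-Laplacian equations on Carnot groups}, Pacific J. Math., 227 (2006) 361--397.

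\end{thebibliography}
\end{document}
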